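# The Kato homology of a rationally connected variety vanishes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a smooth projective separably rationally connected variety over an algebraically closed field. We prove that its Kato homology, with coefficients prime to the characteristic, vanishes in all positive degrees. Over $\mathbb C$ it follows that the Lawson homology of one-cycles on $Y$ equals its integral homology in every degree $\ge2$. This settles the rationally connected case of conjectures of Tian.

## 1. Results

Let $Y$ be a smooth projective connected variety of dimension $d\ge1$ over an algebraically closed field $k$, and let $n$ be invertible in $k$. We fix roots of unity, omit Tate twists, and put $H_q(Y,\mathbb Z/n)=H^{2d-q}_{\text{ét}}(Y,\mathbb Z/n)$.

The *Kato homology* $KH_q(Y,\mathbb Z/n)$ is the homology of the complex with terms $\bigoplus_{\dim y=q}H^q(k(y),\mathbb Z/n)$. It equals $H^{d-q}_{\rm Zar}(Y,\mathscr H^d(\mathbb Z/n))$ [BO]. The norm residue theorem [Voe, GL] gives an exact sequence

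$$\cdots\to KH_{q+1}(Y,\mathbb Z/n)\to CH_1(Y,q-2;\mathbb Z/n)\to H_q(Y,\mathbb Z/n)\to KH_q(Y,\mathbb Z/n)\to\cdots\tag{1}$$

**Theorem A.** *If $Y$ is separably rationally connected, then $KH_q(Y,\mathbb Z/n)=0$ for all $q\ge1$. Hence the cycle map $CH_1(Y,i;\mathbb Z/n)\to H_{i+2}(Y,\mathbb Z/n)$ is an isomorphism for all $i\geq 0$.*

The case $q=d$ says that the top unramified cohomology $H^d_{\rm nr}(Y,\mathbb Z/n)$ vanishes. In contrast, $H^i_{\rm nr}$ can be nonzero on a unirational $d$-fold for each $2\le i\le d-1$ [Sch].

**Theorem B.** *Let $Y$ be rationally connected over $\mathbb C$. For every $q\ge2$, the Lawson cycle map $L_1H_q(Y)\to H_q(Y,\mathbb Z)$ is an isomorphism, and every class in $H_q(Y,\mathbb Z)$ is supported on an algebraic subset of dimension at most $q-1$.*

**Corollary C (Roitman's theorem for one-cycles).** *For $Y$ as in Theorem A and a prime $\ell\ne\operatorname{char}k$, the $\ell$-primary torsion of $CH_1(Y)$ is isomorphic to $H_3(Y,\mathbb Q_\ell/\mathbb Z_\ell)$.*

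**Corollary D.** *In characteristic zero, let $X\to X'$ be a morphism of smooth projective varieties with rationally connected generic fibre. If it has a rational section, as it does when $X'$ is a curve, then it induces isomorphisms on all $KH_q(-,\mathbb Z/n)$.*

### Previous results

The comparisons in Theorems A and B were conjectured by Tian [T2, Conjectures 8.1 and 8.2]; see also the statement RC in [T1]. In degree two they contain Voisin's questions on the integral Hodge conjecture and the Griffiths group for one-cycles. The best previous results known to me are the following.

* The Lawson map is an isomorphism with rational coefficients, and integrally for $q\ge d$ (Peters [Pe], Voineagu [Vg]). It is injective for $q=d-1$; see [HW2, §2].
* Hu and Wu [HW1] proved that it is bijective for $q=2$ and surjective for $q=3,4$, and that its image contains the spherical classes. In [HW2] they proved surjectivity for complete intersections in homogeneous spaces. They record that in general even surjectivity is open for $5\le q<d$.
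* Tian and Xu [TX] proved, in all characteristics, that $H_2$ is algebraic, that the $\ell$-primary Griffiths group vanishes, and that $H_3$ is supported on surfaces. This gives Theorem A for $q\le3$.

What is new is Theorem A for $4\le q\le d$. In Theorem B, surjectivity is new for $5\le q<d$ and injectivity is new for $3\le q\le d-2$.

### Method

The idea of seeking a vanishing theorem for spaces of rational maps comes from Campbell and Hayash [CH]. They prove an Albanese property by taking Cartier duals in families over an arbitrary base, and then showing that the space of rational functions on a curve has trivial dual [CH, §6.4].

We work with the system of all curves in $Y$. The Cartier duals of the torsion Picard groups of these curves form one sheaf $\mathcal A$. Kato homology is carried by families of rational correspondences from $\mathbb P^1$ to $Y$, and such a family has an Abel–Jacobi map to $B\mathcal A$. Theorem A reduces to the vanishing of the dual of this map (Theorem 2.2). No result of [CH] is assumed.

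To prove the vanishing, we express the Abel–Jacobi map through loops pulled back from a square of rational curves. We smooth the square to an elliptic curve, and then move to a cusp where the loop is a vanishing cycle. Tian and Xu use such a passage between two cusps in low degrees. Related degenerations are due to Gabber, Colliot-Thélène and Benoist–Ottem (see [CT]). The smoothing uses combs, as in [Ko, GHS]. The new construction, in §§4–5, carries this out coherently in all degrees and for arbitrary non-reduced families of cycles.

## 2. The Albanese sheaf

By dévissage it suffices to prove Theorem A for $\Lambda=\mathbb Z/\ell\cong\mu_\ell$ with $\ell$ prime. Fix $y_0\in Y(k)$.

### 2.1. Conventions and quoted facts

We use the h-topology on separated $k$-schemes of finite type. Schemes locally of finite type are regarded as sheaves. Let $\mathsf D$ be the derived $\infty$-category of h-sheaves of $\Lambda$-modules.

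For a presheaf of complexes $\mathcal G$, let $|\mathcal G|$ be the total complex of $\mathcal G(\Delta^\bullet)$, where $\Delta^q$ is the algebraic simplex. We identify $\Lambda$ with the presheaf $R\Gamma_{\text{ét}}(-,\Lambda)$; the two agree in $\mathsf D$ and on each $\Delta^q$.

For $X$ proper, put $\mathsf H(X)=R\Gamma(X,\Lambda)^\vee$. Let $\mathcal Z_r(X)$ be the presheaf of equidimensional relative $r$-cycles [SV2], reduced modulo $\ell$. We use the following facts.

**(F1)** Étale cohomology with coefficients in $\Lambda$ satisfies h-descent. Isomorphisms of h-sheaves can be tested on stalks at valuation rings with algebraically closed fraction field [SV1, GK].

**(F2)** The complex $|\mathcal Z_r(X)|$ computes $CH_r(X,*;\Lambda)$ for $X$ smooth projective, and the cycle map $|\mathcal Z_0(X)|\to\mathsf H(X)$ is a quasi-isomorphism [Su, Ke].

**(F3)** For $\mathcal G=\mathcal Z_r(X)$, evaluation on $\Delta^\bullet$ gives $\operatorname{Hom}_{\mathsf D}(\mathcal G,\Lambda[q])\cong H_q(|\mathcal G|)^\vee$. This is [SV1, §§7, 10], with de Jong's alterations in positive characteristic.

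**(F4)** Any two points of $Y$ are the images of $0$ and $\infty$ under a very free map $\mathbb P^1\to Y$. On the space of very free maps, evaluation at two points is smooth, and so is the 1-jet at one point [Ko, II.3.5, IV.3.9].

Let $X$ be smooth projective of dimension $m$, and let $C\subset X\times T$ be closed with projection $\pi:C\to T$. Poincaré duality gives

$$R\Gamma_C(X\times T,\Lambda)[2m]=R\operatorname{Hom}_T(R\pi_*\Lambda,\Lambda).\tag{2}$$

If the fibres of $\pi$ have dimension at most $r$, this complex lies in degrees $\ge-2r$. A relative $r$-cycle $Z$ supported on $C$ defines a class $[Z]$ in degree $-2r$ by fibrewise integration. Since this is the lowest degree, $Z\mapsto[Z]$ is canonically a map of presheaves of complexes. On $\Delta^\bullet$ it gives the usual cycle map [GL].

Call a proper map $\pi:C\to T$ a *curve* if its fibres have dimension at most one. Put

$$H_1(C/T)=\operatorname{Hom}_T(R^1\pi_*\Lambda,\Lambda).$$

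This is the Cartier dual of $\operatorname{Pic}_{C/T}[\ell]$. It is covariant in $C$ and can be pulled back along any $T'\to T$.

By (2), a class $\alpha\in H^{2m}_G(X\times D,\Lambda)$ is a trace map $Rg_*\Lambda\to\Lambda$, where $g:G\to D$ is the projection. Traces commute with base change, and cup product corresponds to composition. If $G$ and $D$ are curves over $T$, the trace induces $\alpha^!:H_1(D/T)\to H_1(G/T)$.

### 2.2. The sheaf $\mathcal A$

Let $C$ run over the closed subsets of $Y\times T$ that are curves over $T$. Define

$$\mathbf M(T)=\operatorname*{colim}_C R\Gamma_C(Y\times T,\Lambda)[2d].$$

Let $\mathcal A$ be the h-sheaf associated with $T\mapsto\operatorname{colim}_C H_1(C/T)$. A curve $X\to T$ with a morphism $f:X\to Y$ gives a map $f_*:H_1(X/T)\to\mathcal A(T)$.

**Lemma 2.1.**

(a) *The zero locus of a section of $\mathcal A$ is closed. A section that vanishes at all geometric points is zero.*

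(b) *The cycle map and the point $y_0$ give an isomorphism in $\mathsf D$*
$$\operatorname{Cone}\big(\mathcal Z_1(Y)[2]\oplus\Lambda\to\mathbf M\big)\cong\mathcal A[1].$$

*Proof.* (a) For curves $C\subset C'$ over an algebraically closed field, $H^2_c(C'\setminus C)\to H^2(C')$ is injective. Hence $H_1(C)\to H_1(C')$ is injective. So the section given by $\gamma:R^1\pi_*\Lambda\to\Lambda$ vanishes at a geometric point exactly when the stalk of $\gamma$ does. The image of $\gamma$ is a subsheaf of a constant sheaf, so its nonzero stalks form an open set. Every section is h-locally of this form, and h-covers are topological quotient maps.

(b) Let $R$ be a valuation ring with algebraically closed fraction field $L$, and let $j:\operatorname{Spec}L\to\operatorname{Spec}R$. All local rings of $R$ are strictly henselian, so $Rj_*\Lambda=\Lambda$. Also, every curve in $Y_L$ has a flat, finitely presented closure in $Y_R$. By (2), the stalk of $\mathbf M$ at $R$ is therefore $\operatorname{colim}_{C\subset Y_L}\mathsf H(C)$.

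Its $H_0$ is $\Lambda$, because any two points lie on a connected curve. Its $H_1$ is the stalk of $\mathcal A$, because $j_*\Lambda=\Lambda$. Its $H_2$ is the group of one-cycles on $Y_L$ modulo $\ell$. This is the stalk of $\mathcal Z_1(Y)$, since a relative cycle over an integral base is determined by its generic fibre, and flat closures define relative cycles. ∎

### 2.3. The Abel–Jacobi torsor

Let $P=\mathbb P^1$ with coordinate $x$. A cycle $Z\in\mathcal Z_1(Y\times P)(T)$ has a class in $H^{2d}_{|Z|}(Y\times P\times T,\Lambda)$. Restriction to $x=\infty$ defines a map

$$c:\mathcal Z_1(Y\times P)\to\mathbf M.$$

Composing with $\mathbf M\to\mathcal A[1]$ gives an $\mathcal A$-torsor $\mathcal T(Z)$ on $T$. Its local sections are the null-homotopies of the image of $c(Z)$.

Restriction to $\infty$ likewise gives $c_0:\mathcal Z_0(P)\to\Lambda[2]$. Put $\mathcal V=\mathcal Z_1(Y)\otimes\mathcal Z_0(P)$. Compatibility of cycle classes with products gives a commutative square

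$$\begin{array}{ccc}\mathcal V&\longrightarrow&\mathcal Z_1(Y\times P)\\ \downarrow{\scriptstyle 1\otimes c_0}&&\downarrow{\scriptstyle c}\\ \mathcal Z_1(Y)[2]&\longrightarrow&\mathbf M.\end{array}\tag{3}$$

So if $Z$ is the image of a section $v$ of the h-sheafification $\mathcal V_h$, then $\mathcal T(Z)$ has a canonical section $\xi_v$.

**Theorem 2.2.** *Let $T$ be affine, let $\partial T\subset T$ be closed, and let $Z\in\mathcal Z_1(Y\times P)(T)$. Suppose that $Z|_{\partial T}$ is the image of $v\in\mathcal V_h(\partial T)$. Then the map of pairs*
$$\mathrm{AJ}:(T,\partial T)\to(B\mathcal A,*)$$
*defined by $(\mathcal T(Z),\xi_v)$ induces zero on cohomology with coefficients in $\Lambda$.*

*Proof that Theorem 2.2 implies Theorem A.* Identify $\mathsf H(Y)$ with the presheaf $T\mapsto R\Gamma(Y\times T,\Lambda)[2d]$, and put

$$\mathbf K=\operatorname{Cone}\big(\mathcal Z_1(Y)[2]\oplus\Lambda\to\mathsf H(Y)\big),\qquad \mathbf K'=\operatorname{Cone}\big(\mathcal V\to\mathcal Z_1(Y\times P)\big).$$

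By (1) and (F2), we must show that $H_q|\mathbf K|=0$ for $q\ge1$. Forgetting supports in (3) gives a map $\mathbf K'\to\mathbf K$. In $\mathsf D$ it factors through $\mathcal A[1]$, by Lemma 2.1(b).

By (F2) and the projective bundle formula,

$$|\mathcal V|\simeq|\mathcal Z_1(Y)|\oplus|\mathcal Z_1(Y)|[2],\qquad|\mathcal Z_1(Y\times P)|\simeq|\mathcal Z_1(Y)|\oplus\mathsf H(Y).$$

In both cases the first summand consists of cycles placed at $x=0$. The maps $1\otimes c_0$ and $c$ induce the projections onto the second summands. Hence $H_q|\mathbf K'|\cong H_q|\mathbf K|$ for $q\ge1$.

Suppose $0\ne\beta\in H_q|\mathbf K|$. By (F3) and the five lemma, there is a morphism $\Theta:\mathbf K\to\Lambda[q]$ with $\Theta(\beta)\neq0$. Represent $\beta$ by a cycle $(Z,v)$ in the normalized complex of $\mathbf K'$. Thus $Z\in\mathcal Z_1(Y\times P)(\Delta^q)$ is the image of $v$ on one face and zero on the others, and all faces of $v$ vanish. Extend $v$ by zero to $\partial\Delta^q$.

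The pair $(Z,v)$ pulls $\Theta$ back to a class in $H^q(\Delta^q,\partial\Delta^q;\Lambda)$ whose value on the fundamental simplex is $\Theta(\beta)$. This class is $\mathrm{AJ}^*\theta$, where $\theta\in H^q(B\mathcal A,*;\Lambda)$ is given by $\mathcal A[1]\to\mathbf K\to\Lambda[q]$. It vanishes by Theorem 2.2, a contradiction. ∎

Sections 3–6 prove Theorem 2.2.

## 3. A vanishing statement from two cusps

In $\mathbb P^1_u\times\mathbb P^1_\lambda$, let $\square$ be the union of the four lines $u=0,\infty$ and $\lambda=0,\infty$. Orient its loop so that it runs from $\lambda=0$ to $\lambda=\infty$ along $u=0$.

Take the pencil spanned by $\square$ and a smooth curve of bidegree $(2,2)$. Let $E$ be its geometric generic fibre, defined over an algebraic closure $\Omega$ of the function field of the pencil. Let $V\subset\Omega$ be a valuation ring over the member $\square$. The $j$-invariant of $E$ has a pole at $V$, so it is not constant.

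The specialization map $H^1(\square,\Lambda)\to H^1(E,\Lambda)$ is injective. By the self-duality of $\operatorname{Pic}(E)[\ell]=H^1(E,\Lambda)$, there is a class $e\ne0$ such that the functional

$$b=\int_E(-\cup e)$$

restricts to the oriented loop on $H^1(\square,\Lambda)$.

The modular curve $X_1(\ell)_k$ is irreducible [KM], and $(E,e)$ is a geometric generic point of it. Choose a valuation ring $V'\subset\Omega$ over the cusp given by the Tate curve with the point $\zeta_\ell\in\mu_\ell$. Over $V'$, the curve $E$ has a model whose special fibre is a nodal cubic, and $e$ extends to this model.

Spreading out, we get smooth pointed curves $(S,0)$ and $(S',0')$, with $0$ and $0'$ the centres of $V$ and $V'$, such that $S^\circ:=S\setminus0=S'\setminus0'$. They carry:

* a flat family $\mathcal E\subset\mathbb P^1_u\times\mathbb P^1_\lambda\times S$ with $\mathcal E_0=\square$;
* a flat projective family $\mathcal E'\to S'$ with $\mathcal E'_{0'}$ a nodal cubic, and a class $e\in H^1(\mathcal E',\Lambda)$.

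The two families agree and are smooth over $S^\circ$. The functional $b$ extends uniquely to $b\in H_1(\mathcal E/S)$, because $\Lambda_S$ is the direct image of $\Lambda_{S^\circ}$. Its value at $0$ is the oriented loop.

For a geometric point $s$ of $S'$ and a one-cycle $\zeta$ on $Y\times\mathcal E'_s$, put

$$\phi(\zeta)=\mathrm{pr}_{Y*}(\zeta\cap e)\in\mathcal A(s).$$

Here $\zeta\cap e$ is the functional $\alpha\mapsto\int_\zeta\alpha\cup e$. Let $\mathcal A^e\subset\mathcal A\times S'$ consist of the sections that have this form at every geometric point. It is a sheaf of groups over $S'$. Let $B\mathcal A^e$ be its classifying space over $S'$.

On $S$-schemes, let $\Lambda_V$ be the coefficient complex $W\mapsto R\Gamma(W\times_S\operatorname{Spec}V,\Lambda)$. Define $\Lambda_{V'}$ and $\Lambda_\Omega$ in the same way. All three satisfy h-descent.

**Proposition 3.1.** *Every $\theta\in H^q(B\mathcal A,*;\Lambda)$ maps to zero in $H^q(B\mathcal A^e,S';\Lambda_\Omega)$.*

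*Proof.* The map factors through $H^q(B\mathcal A^e,S';\Lambda_{V'})$. We show that this group is zero.

Let $H$ be the disjoint union of all fibre powers over $S'$ of the Hilbert scheme of curves in $Y\times\mathcal E'$. A flat family of curves has a trace $R^2\pi_*\Lambda\to\Lambda$. Composing it with $\cup\,e$ and summing over the factors defines a map $\phi:H\to\mathcal A^e$.

Take any map $T'\to\mathcal A^e$. By Lemma 2.1(a), the sheaf $T'\times_{\mathcal A^e}H$ is represented by a closed subscheme of $T'\times_{S'}H$. It is therefore a disjoint union of projective $T'$-schemes. Their images contain the generic points of $T'$, so finitely many of them cover $T'$.

Thus $H\to\mathcal A^e$ is an epimorphism, and its Čech nerve consists of disjoint unions of projective $S'$-schemes. The same holds for each fibre power $(\mathcal A^e)^p$. Proper base change gives

$$R\Gamma\big((\mathcal A^e)^p,\Lambda_{V'}\big)=R\Gamma\big((\mathcal A^e)^p\times_{S'}0',\Lambda\big).$$

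A map from a normal curve to the nodal cubic factors through $\mathbb P^1$, so it pulls $e$ back to zero. Hence $\phi=0$ over $0'$, and $\mathcal A^e\times_{S'}0'$ is a point. So every term of the nerve $B\mathcal A^e$ has the same $\Lambda_{V'}$-cohomology as $S'$. ∎

## 4. A cocycle for the Abel–Jacobi torsor

Fix $T,\partial T,Z,v$ as in Theorem 2.2. For an object over $T$, the prefix $\partial$ denotes its restriction to $\partial T$. We use the following criterion twice.

$(\ast)$ *A poset $Q$ is contractible if, for each finite $Q_0\subset Q$, there are $a_0\in Q$ and an order-preserving map $\mu:Q_0\to Q$ with $a\le\mu(a)\ge a_0$ for all $a\in Q_0$.*

Indeed, the inclusion of every finite subposet is then null-homotopic.

### 4.1. A flat support

There is a relative complete intersection curve $C\subset Y\times P\times T$ containing $|Z|$.

To construct it, suppose that $|Z|$ lies in a relative complete intersection $X$ of relative dimension at least two. Choose a finite-dimensional space $M$ of sections of some $\mathcal O(m_0)$ that cuts out $|Z|$. For $t\in T(k)$, vanishing on a given component of $X_t$ imposes at least $m+1$ linear conditions on $M\otimes H^0(Y\times P,\mathcal O(m))$. So for $m\ge\dim T$, a general element vanishes on no component of any fibre. Cut $X$ by it and repeat.

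The map $C\to T$ is flat with Cohen–Macaulay fibres.

### 4.2. A simplicial resolution of $T$

By (F4), there is a quasi-projective family $N$ of maps $\rho:\mathbb P^1_\lambda\to Y$ with $\rho(\infty)=y_0$, such that $\rho\mapsto\rho(0)$ is a smooth surjection $N\to Y$.

For $a\in k$, let $C_a=C\cap\{x=a\}$. Over the open subset of $T$ where $C_a$ is finite, it is also flat. Let $N_a$ be the Weil restriction that parametrizes lifts of $C_a\to Y$ to $N$. It is smooth and surjective over that open subset. Each point of $T$ lies in this subset for all but finitely many $a$.

We define a category over $T$.

* An *object* $\mathbf a$ consists of disjoint finite sets $\Sigma^+,\Sigma^-\subset k$ with $|\Sigma^+|=|\Sigma^-|+1$, together with a point $\rho_a$ of $N_a$ for each $a\in\Sigma:=\Sigma^+\cup\Sigma^-$.
* We write $\mathbf a\le\mathbf a'$ if $\Sigma^\pm\subset\Sigma'^\pm$ and the $\rho_a$ agree. In that case put $m=|\Sigma'^+\setminus\Sigma^+|$. An *arrow* $\mathbf a\to\mathbf a'$ is a polynomial $F=\sum_{r=0}^m F^{(r)}(x)u^r$ with $\deg F^{(r)}\le m$ and

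$$F^{(0)}=\prod_{a\in\Sigma'^+\setminus\Sigma^+}(x-a),\qquad F^{(m)}=\prod_{a\in\Sigma'^-\setminus\Sigma^-}(x-a).$$

Composition is multiplication of polynomials. We regard $F$ as a form of bidegree $(m,m)$ on $P\times\mathbb P^1_u$. The nerve of this category is a simplicial scheme $T_\bullet$ over $T$.

**Lemma 4.1.** *The map $(T_\bullet,\partial T_\bullet)\to(T,\partial T)$ is an isomorphism on cohomology.*

*Proof.* Forgetting the polynomials is an affine space bundle in each simplicial degree. So we may replace the category by the poset of objects. It suffices to show that this poset is contractible over every strictly henselian local $T$-scheme.

Given finitely many objects, choose two new points $a^+,a^-\in k$ and points of $N_{a^+}$ and $N_{a^-}$. Let $\mu$ adjoin both, and let $a_0$ be the object consisting of $a^+$ alone. Now apply $(\ast)$. ∎

### 4.3. Sections of the torsor

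For an object $\mathbf a$ over a $T$-scheme $T'$, consider the ladder

$$\Gamma=(P\times\{0,\infty\})\cup(\Sigma\times\mathbb P^1_\lambda)\subset P\times\mathbb P^1_\lambda.$$

Write $\Gamma_\infty=P\times\{\infty\}$ and $o=(\infty,0)$. Define

$$\Phi:C_{T'}\times_P\Gamma\to Y$$

to be the projection $C\to Y$ over $\lambda=0$, the constant map $y_0$ over $\lambda=\infty$, and $\rho_a$ on $C_a\times\mathbb P^1_\lambda$. These maps agree on the scheme-theoretic intersections, so they glue.

The class $[Z]$ is a trace for $C\to P\times T$. Pull it back to $\Gamma$, dualize, and push forward by $\Phi$. This gives

$$\psi=\Phi_*[Z]^!:\mathsf H(\Gamma)\to\mathbf M(T').$$

At $o$ this map is $c(Z)$. On $\Gamma_\infty$ it factors through $\Lambda\cdot y_0$. Hence every 1-chain from $o$ to $\Gamma_\infty$ gives a section of $\mathcal T(Z)$.

Up to homology, such a chain is determined by its flow through the rungs, which is an element $\delta\in\Lambda[\Sigma]$ of degree one. Call the resulting section $\psi(\delta)$. It does not change when $\Sigma$ is enlarged. The elements of degree zero form $H_1(\Gamma)$, and

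$$\psi(\delta')-\psi(\delta)=\Phi_*[Z]^!(\delta'-\delta)\in\mathcal A(T').\tag{4}$$

Put $\xi_{\mathbf a}=\psi(\Sigma^+-\Sigma^-)$. This trivializes $\mathcal T(Z)$ over $T_0$.

**Lemma 4.2.** *Over $\partial T_0$ we have $\xi_{\mathbf a}=\xi_v$.*

*Proof.* By Lemma 2.1(a) we may work at a geometric point. There $v=\sum z_i\otimes[x_i]$, with distinct points $x_i$ and nonzero cycles $z_i$. The curve $C$ contains $|z_i|\times\{x_i\}$, so $x_i\notin\Sigma$. By additivity, we may assume $v=z\otimes[x_1]$.

Then $\psi$ is a sum of two terms, supported at $(x_1,0)$ and $(x_1,\infty)$. The second factors through $\Lambda\cdot y_0$. The first is the composite

$$\mathsf H(\Gamma,\Gamma_\infty)\to\Lambda[2]\xrightarrow{\,z\,}\mathcal Z_1(Y)[2]\to\mathbf M,$$

whose first arrow is the class of the smooth point $(x_1,0)$. At $o$ this is the factorization (3). So the induced map $\mathsf H(\Gamma,\Gamma_\infty)\to\mathcal A[1]$ has a null-homotopy that restricts to $\xi_v$ at $o$. It follows that $\psi(\delta)=\xi_v$ for every $\delta$. ∎

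### 4.4. Curves over $\mathcal E$

For an arrow $F:\mathbf a\to\mathbf a'$ over $T'$, put

$$X_F=\{F(x,u)=0\}\subset C_{T'}\times\mathcal E.$$

This is a flat curve over $T'\times S$ with Cohen–Macaulay fibres. Since $C_t\times\mathcal E_s$ is Cohen–Macaulay, it is enough to check that $F$ vanishes on none of its components. A component of $\mathcal E_s$ dominates $\mathbb P^1_u$ or lies over $u\in\{0,\infty\}$. A component of $C_t$ dominates $P$ or lies over a point outside $\Sigma'$. The forms $F^{(0)}$ and $F^{(m)}$ vanish only on $\Sigma'$, so the check is complete.

Let $[F]$ be the class of the divisor $F=0$ in cohomology with supports. Then $[Z]\cup[F]$ is a trace for $X_F\to T'\times\mathcal E$. Define

$$\gamma_F=([Z]\cup[F])^!\,b\in H_1(X_F/T'\times S).$$

Since $[F_1F_2]=[F_1]+[F_2]$, on $X_{F_1F_2}$ we have

$$\gamma_{F_1F_2}=\gamma_{F_1}+\gamma_{F_2}.\tag{5}$$

Now set $s=0$, and let $D=\{F=0\}\subset P\times\square\times T'$. Forgetting $u$ maps $D$ into the ladder $\Gamma$ of $\mathbf a'$. This holds scheme-theoretically. Near $u=\lambda=0$, the equations $u\lambda=0$ and $F=0$ imply $\lambda F^{(0)}(x)=0$, and the other corners are alike. Composing with $\Phi$, we obtain a morphism

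$$f_F:X_{F,0}\to Y.$$

**Lemma 4.3.** *We have $f_{F*}(\gamma_F|_{s=0})=\xi_{\mathbf a'}-\xi_{\mathbf a}$.*

*Proof.* By composition and base change of traces, the left side is $\Phi_*[Z]^!\eta$, where $\eta\in H_1(\Gamma)$ is the image of $[F]^!b$.

Over the interior of the side $u=0$, the map $D\to\square$ is the trivial cover with sheets $\Sigma'^+\setminus\Sigma^+$. Over the interior of the side $u=\infty$, it is the trivial cover with sheets $\Sigma'^-\setminus\Sigma^-$. The loop $b$ runs along these two sides in opposite $\lambda$-directions. So the flow of $\eta$ through the rungs is $(\Sigma'^+-\Sigma'^-)-(\Sigma^+-\Sigma^-)$. Now apply (4). ∎

By Lemmas 4.2 and 4.3, the pullback of $\mathrm{AJ}$ to the pair $(T_\bullet,\partial T_\bullet)$ is given by the cocycle $F\mapsto f_{F*}(\gamma_F|_{s=0})$.

## 5. Smoothing the cocycle

The curves $X_F$ and the loops $\gamma_F$ are already defined over $S$. It remains to deform the maps $f_F$, compatibly with the simplicial structure.

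For a simplex $(F_1,\dots,F_p)$, write $X=X_{F_1\cdots F_p}$, and let $f:X_0\to Y$ be the map of §4.4. Thus $X$ is a flat curve over $T_p\times S$. Each simplicial operator replaces $X$ by a closed subscheme and $f$ by its restriction.

Fix a projective embedding of $Y\times P\times\mathbb P^1_u\times\mathbb P^1_\lambda$. Let $\mathfrak J$ be the set of pairs $j=(g_j,h_j)$ of forms over $k$ of equal positive degree, and put $G_j=\{g_j=0\}\subset X$.

Call a finite set $J\subset\mathfrak J$ *admissible* at a point of $T_p\times S$ if, on that fibre, the $G_j$ for $j\in J$ are finite and pairwise disjoint, and each $h_j$ is nowhere zero on $G_j$. This is an open condition. Where it holds, the $G_j$ are finite and flat.

For $J$ admissible and $\epsilon\in\mathbb A^J$, define

$$X_{J,\epsilon}=\{g_jw_j=\epsilon_jh_j\text{ for all }j\in J\}\subset X\times(\mathbb P^1)^J.$$

Locally on $X$ at most one $g_j$ vanishes, and it is a nonzerodivisor on fibres. So this family is flat. The fibres of $X_{J,\epsilon}\to X$ are points or copies of $\mathbb P^1$, so this map is an isomorphism on relative $H_1$. For $\epsilon=0$ we get the comb formed by $X$ and the teeth $G_j\times\mathbb P^1$, attached at $w_j=0$.

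For finite sets $I\subset J$, consider the tuples $(\sigma,s,\epsilon,\tilde f)$ in which

* $(\sigma,s)\in T_p\times S$ is a point where $J$ is admissible;
* $\epsilon\in\mathbb A^I\subset\mathbb A^J$;
* $\tilde f:X_{J,\epsilon}\to Y$ is a morphism.

They form a scheme locally of finite type. At a point with residue field $\kappa$, the obstruction to extending $\tilde f$ along a first-order change of $\epsilon$ is a linear map

$$\mathrm{ob}:\kappa^I\to H^1(X_{J,\epsilon},\tilde f^*T_Y).$$

Let $W_p(I,J)$ be the open subscheme where $\mathrm{ob}$ is surjective.

The scheme $W_p(I,J)$ is smooth over $T_p\times S$. Indeed, the obstruction to lifting $\tilde f$ across a small extension lies in this $H^1$, and it can be cancelled by changing the lift of $\epsilon$.

Order the pairs by $(I,J)\le(I',J')$ if $I\subset I'\subset J'\subset J$. Discarding the teeth in $J\setminus J'$ defines a map $W_p(I,J)\to W_p(I',J')$. Restriction to subcurves defines the simplicial operators. Both operations preserve the surjectivity of $\mathrm{ob}$, because coherent $H^1$ on a curve surjects onto $H^1$ on a closed subscheme. So $W_p(I,J)$ is a functor of $[p]\in\Delta^{\rm op}$ and of $(I,J)$.

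Let $U_p(I,J)\subset W_p(I,J)$ be the subfunctor where $s=0$, $\epsilon=0$, $\tilde f|_{X_0}=f$, and all teeth are very free.

**Lemma 5.1.** *The map $\operatorname{hocolim}_{(I,J)}U_p(I,J)\to T_p$ is a weak equivalence on étale stalks.*

*Proof.* Fix $\sigma\in T_p(R)$, where $R$ is strictly henselian with residue field $\kappa$. A *comb* is an admissible set $J$ together with families of very free curves $\tau_j:G_j\times\mathbb P^1\to Y$ such that $\tau_j(-,0)=f|_{G_j}$.

Since the teeth are free, the obstruction space of a comb is $O=H^1(X_{0,\kappa},f^*T_Y)$. Up to sign, the $j$-th column of $\mathrm{ob}$ is the coboundary of

$$\frac{h_j}{g_j}\,\partial_w\tau_j(-,0)\in H^0\big(G_{j,\kappa},f^*T_Y(G_j)\big).\tag{6}$$

To see this, use (F4) to extend $\tau_j$ to a map $\tilde\tau(z,w)$, for $z$ in the henselization of $X_{0,\kappa}$ along $G_{j,\kappa}$, with $\tilde\tau(z,0)=f(z)$. The first-order deformation maps to $Y$ by $\tilde\tau$ near the tooth, and by $f$ away from it. On the overlap $w=\epsilon h_j/g_j$, so the two maps differ by $\epsilon(h_j/g_j)\partial_w\tilde\tau(z,0)$.

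Call a comb *sufficient* if these classes span $O$. Let $Q$ be the poset of sufficient combs, ordered by inclusion. The fibre of the homotopy colimit over $\sigma$ is the nerve of the poset of intervals in $Q$, which is a subdivision of the nerve of $Q$. So we must show that $Q$ is contractible.

Given finitely many combs, we construct a sufficient comb whose divisors avoid theirs. Choose a new pair $(g,h)$ of large degree such that $G=\{g=0\}$ is finite, avoids the previous divisors and the zeros of $h$, and satisfies $H^1(X_{0,\kappa},f^*T_Y(G))=0$. Then the coboundary from the space in (6) onto $O$ is surjective.

By (F4) and Weil restriction, the scheme of very free teeth along $G$ is smooth over $R$. Its closed fibre is nonempty and maps smoothly, by $\tau\mapsto\partial_w\tau(-,0)$, to the vector space $H^0(G_\kappa,f^*T_Y)$. Since $\kappa$ is separably closed, there is a tooth over $\kappa$ whose class lies outside any given proper subspace of $O$. This tooth lifts to $R$. Repeating at most $\dim O$ times, we obtain the required comb $a_0$.

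Now apply $(\ast)$ with $\mu(a)=a\cup a_0$. ∎

## 6. Proof of Theorem 2.2

Let $\mathbf U\to\mathbf W$ be the homotopy colimits of $U_p(I,J)\to W_p(I,J)$ over all indices. By Lemmas 4.1 and 5.1,

$$H^q(T,\partial T;\Lambda)\cong H^q(\mathbf U,\partial\mathbf U;\Lambda).\tag{7}$$

Consider the maps

$$W_p(I,J)\to\mathcal A^p,\qquad(\sigma,s,\epsilon,\tilde f)\mapsto(\tilde f_*\gamma_{F_1},\dots,\tilde f_*\gamma_{F_p}).$$

They are unchanged when teeth are discarded, and they are simplicial by (5). So they define a map $\omega:\mathbf W\to B\mathcal A$. It has two properties.

*Over $S^\circ$, the map $\omega$ factors through $B\mathcal A^e$.* At a geometric point with $s\in S^\circ$, the class $[Z]\cup[F_r]$ is that of the one-cycle

$$\zeta=(Z\times\mathcal E_s)\cdot\operatorname{div}F_r$$

on $X$. The projection formula gives $\gamma_{F_r}=\zeta\cap e$. If $\tilde\zeta$ is the strict transform of $\zeta$ on $X_{J,\epsilon}$, then

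$$\tilde f_*\gamma_{F_r}=\phi\big((\tilde f,\mathrm{pr}_{\mathcal E})_*\tilde\zeta\big).$$

*Over $\partial T$, the cocycle defining $\omega$ is zero.* At a geometric point over $\partial T\times S^\circ$, we have $Z=\sum z_i\times\{x_i\}$ with $x_i\notin\Sigma$. Each $F_r(x_i,u)$ is a nonzero form in $u$. So every component of $\zeta$ lies over a point of $\mathcal E_s$, and $\zeta\cap e=0$. The scheme $\partial W_p(I,J)$ is flat over $S$, so such points are dense in it. By Lemma 2.1(a), the cocycle vanishes on all of $\partial W_p(I,J)$.

Thus $\omega$ is a map of pairs $(\mathbf W,\partial\mathbf W)\to(B\mathcal A,*)$. By §4, its restriction to $(\mathbf U,\partial\mathbf U)$ is the pullback of $\mathrm{AJ}$.

Let $\theta\in H^q(B\mathcal A,*;\Lambda)$. Each $W_p(I,J)$ is smooth over the product $T_p\times S$, so it is locally acyclic over $S$ [SGA4½, Th. finitude, 2.16]. The same holds for $\partial W_p(I,J)$. Hence

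$$H^q(\mathbf W,\partial\mathbf W;\Lambda_V)\xrightarrow{\ \sim\ }H^q(\mathbf W,\partial\mathbf W;\Lambda_\Omega).$$

By the first property and Proposition 3.1, the class $\omega^*\theta$ vanishes on the right. So it vanishes on the left.

The space $\mathbf U$ lies over $0\in S$, where $\Lambda_V=\Lambda$. Therefore $\omega^*\theta$ vanishes in $H^q(\mathbf U,\partial\mathbf U;\Lambda)$. By (7), $\mathrm{AJ}^*\theta=0$. This proves Theorem 2.2, and with it Theorem A. ∎

## 7. The consequences

**Proof of Theorem B.** Lawson homology modulo $\ell$ is computed by $|\mathcal Z_1(Y)|$ [SV1, Theorem 9.1], compatibly with cycle maps (see [HW2, §2]). By Theorem A, the cone of the Lawson map to reduced homology is acyclic modulo every prime. It is also acyclic rationally [Pe, Vg]. Hence it is acyclic.

For the statement on supports, the sheaf $\mathscr H^d(\mathbb Z)$ is torsion free with reduction $\mathscr H^d(\mathbb Z/\ell)$, and the group $H^{d-q}(Y,\mathscr H^d(\mathbb Z))$ is torsion for $q\ge1$ [CTV, Theorem 3.1, Proposition 3.3]. Its $\ell$-torsion is a quotient of $KH_{q+1}(Y,\mathbb Z/\ell)=0$, so the group is zero. The kernel of the edge map from $H_q(Y,\mathbb Z)$ to this group consists of the classes supported in dimension at most $q-1$ [BO]. ∎

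**Proof of Corollary C.** Theorem A gives an exact sequence

$$0\to CH_1(Y,1)\otimes\mathbb Q_\ell/\mathbb Z_\ell\to H_3(Y,\mathbb Q_\ell/\mathbb Z_\ell)\to CH_1(Y)[\ell^\infty]\to0.$$

An element of $CH_1(Y,1)$ is defined over a finitely generated field. Its class in $H^{2d-3}(Y,\mathbb Q_\ell(d-1))$ is then a Galois invariant in a representation of weight $-1$, so it is zero. Hence the first map is zero. ∎

**Proof of Corollary D.** We use Weil restriction, a device also used in [TX, §8]. Correspondences act on Kato homology, and those supported over a divisor of the source act as zero [CTV]. So finite correspondences defined on dense open subsets act functorially.

Write $K=k(X')$ as a finite extension of a purely transcendental field $K_0$. Let $R$ be the Weil restriction of $X_K$ to $K_0$. A smooth projective $k$-model $X_1$ of $R$ is rationally connected [GHS].

Over $\overline{K_0}$, the scheme $X_K$ becomes the disjoint union of its conjugates, and $R$ becomes their product. Let $\beta:X_K\to R$ fill the other coordinates with the conjugates of the rational section. Let $\alpha$ be the finite correspondence from $R$ to $X_K$ given by the sum of the projections. Both are defined over $K_0$, and $\alpha\beta-\mathrm{id}$ factors through $X_K\to\operatorname{Spec}K$.

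For $q\ge1$ we have $KH_q(X_1)=0$, so $KH_q(X)\to KH_q(X')$ is injective. The rational section makes it surjective. In degree zero both groups are $\mathbb Z/n$. ∎
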